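\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\eproof}{\mbox{\ }\hfill $\Box$ \par \vskip 10pt}
\newcommand{\Op}{{\rm Op}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\fq}{\mathfrak q}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{corol}[Theorem]{Corollary}

\begin{document}

\title{On the geometric control of the anisotropic elasticity system by the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove a theorem of Bardos-Lebeau-Rauch type for the elasticity system with an arbitrary smooth stiffness tensor, in a bounded or exterior domain whose boundary is damped on one part and free on the rest. If every bounded ray is absorbed by the damped part, the resolvent satisfies the non-trapping estimate. Nothing is assumed about the multiplicity of the characteristics, the order of contact with the boundary, or the surface waves. The proof represents the energy of a quasi-mode as a superposition of bulk, gliding and surface rays. We deduce exponential decay in bounded analytic or isotropic media. For homogeneous isotropic media under the multiplier condition, we obtain a necessary and sufficient condition on the geodesics of the boundary.
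\end{abstract}

\section{Introduction and statement of results}

Let $\Omega\subset{\bf R}^d$, $d\ge2$, be a connected open set with a smooth compact boundary $\Gamma$ and outer unit normal $\nu$. Thus $\Omega$ is a bounded body or the exterior of an obstacle. The elasticity operator and the traction are
$$(\Delta_eu)_i=\sum_{j,k,l}\partial_j(c_{ijkl}\partial_lu_k),\qquad (Bu)_i=\sum_{j,k,l}\nu_jc_{ijkl}\partial_lu_k|_\Gamma .$$
The density $\rho>0$ and the real coefficients $c_{ijkl}$ are smooth on $\overline\Omega$, and
$$c_{ijkl}=c_{jikl}=c_{klij},\qquad \sum c_{ijkl}e_{ij}e_{kl}>0\quad\mbox{for real symmetric }e\ne0.\eqno{(1.1)}$$
The medium is homogeneous if all these functions are constant, and isotropic if $c_{ijkl}=\lambda_0\delta_{ij}\delta_{kl}+\mu_0(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})$. When $\Omega$ is unbounded, we take it homogeneous and isotropic for large $|x|$. We consider the problem
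$$\left\{\begin{array}{l}
(\rho\partial_t^2-\Delta_e)u=0\quad\mbox{in}\quad(0,+\infty)\times\Omega,\\
Bu+A\partial_tu=0\quad\mbox{on}\quad(0,+\infty)\times\Gamma,
\end{array}\right.\eqno{(1.2)}$$
where $A$ is a smooth real symmetric matrix-valued function such that
$$aI\le A\le CaI,\qquad 0\le a\in C^\infty(\Gamma),\qquad\Gamma_0:=\{a>0\}\ne\emptyset.\eqno{(1.3)}$$
The conditions (1.1) and (1.3) are assumed throughout. The question is which sets $\Gamma_0$ produce uniform decay.

For the scalar wave equation the answer is the geometric control condition of Bardos-Lebeau-Rauch \cite{BLR}, which rests on the propagation theorem of Melrose-Sj\"ostrand \cite{MS}. For elasticity, the multiplier method applies when the undamped part of the boundary is clamped and suitably star-shaped (see \cite{La}, \cite{Ho}, \cite{AK}). The microlocal energy of the clamped isotropic system was described by Burq-Lebeau \cite{BL}.

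A free boundary is harder, because the uniform Lopatinski condition fails and surface waves appear. They create resonances converging to the real axis for every isotropic obstacle \cite{SV}. In the isotropic case the propagation of singularities was studied by Taylor \cite{T} and Yamamoto \cite{Y}, and a criterion for control and stabilization was put forward in the note of Bardos-Masrour-Tatout \cite{BMT}. Khenissi-Vodev \cite{KV} considered the exterior of a strictly convex obstacle in a homogeneous isotropic medium. They proved the non-trapping estimate for (1.2) when $\Gamma_0=\Gamma$. Assuming only that all geodesics of $\Gamma$ meet $\Gamma_0$, they obtained a weaker estimate for a weaker dissipation.

In an anisotropic medium the characteristics change multiplicity, several modes can glance at once, and surface waves can disappear or be faster than some bulk waves. The results \cite{N}, \cite{HU}, \cite{Ha} concern regions where the structure of the problem does not change, and Ivrii \cite{I} gives general microhyperbolic propagation estimates for symmetric systems. We know of no geometric control theorem for anisotropic elasticity with a free boundary. Our purpose is to prove one, with no structural assumption.

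We first describe the rays. Set
$$p(x,\xi)=\Big(\sum_{j,l}c_{ijkl}\xi_j\xi_l-\rho\delta_{ik}\Big)_{i,k},\qquad\Sigma=\{(x,\xi):x\in\overline\Omega,\ \det p(x,\xi)=0\},$$
and write $H_f$ for the Hamilton field of $f$. Let ${\cal V}(x,\xi)$ be the convex hull of the vectors $\frac12H_{\langle pe,e\rangle}(x,\xi)$, where $e\in\ker p(x,\xi)$, $\rho|e|^2=1$, is held fixed in the differentiation. Where the multiplicity is constant, ${\cal V}$ consists of the usual Hamilton vector alone. At a conical point it contains the velocities of conical refraction. A {\it free ray} is a locally Lipschitz curve in $\Sigma$ with $(\dot x,\dot\xi)\in{\cal V}(x,\xi)$ almost everywhere.

In a collar of $\Gamma$ write $x=y-s\nu(y)$, $0\le s<s_0$. Let $\sigma$ be dual to $s$ and let $z=(y,\eta)\in T^*\Gamma$ be the remaining variables. Put $n=\nabla s$ and $\xi=\zeta+\sigma n$ with $\zeta\perp n$. Vectors are always written in Cartesian components. Then
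$$p=p_2\sigma^2+(p_1+p_1^*)\sigma+p_0,\qquad b:=p_2\sigma+p_1=\Big(\sum_{j,l}c_{ijkl}n_j\xi_l\Big)_{i,k},$$
where $p_j=p_j(s,z)$ and $p_2>0$. With $D_\tau=-i\partial_\tau$, consider the problem
$$p(0,z,D_\tau)\phi=0\quad\mbox{for }\tau>0,\qquad b(0,z,D_\tau)\phi|_{\tau=0}=0.\eqno{(1.4)}$$
A {\it surface wave} at $z$ is a non-zero solution in $L^2({\bf R}^+)$; it decays exponentially. Holding $\phi$ fixed, define a function on $T^*\Gamma$ by
$$\ell_\phi=\int_0^\infty\big(\langle p_2D_\tau\phi,D_\tau\phi\rangle+2{\rm Re}\,\langle p_1\phi,D_\tau\phi\rangle+\langle p_0\phi,\phi\rangle\big)\big|_{s=0}\,d\tau .$$
Let ${\cal W}(z)$ be the closed convex hull of the following vectors:
\begin{itemize}
\item $\frac12H_{\ell_\phi}(z)$, where $\phi$ is a surface wave at $z$ with $\rho\|\phi\|^2=1$;
\item the $z$-components of those vectors in ${\cal V}(0,z,\sigma)$, $\sigma\in{\bf R}$, whose $s$-component is zero.
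\end{itemize}

We also need a set of points along which waves cannot creep. A point of $\Sigma$ over $\Gamma$ near which the multiplicity is constant is {\it diffractive} if $\dot s=0$ and $\ddot s>0$ along the Hamilton flow. Let ${\cal D}$ be the set of $z\in T^*\Gamma$ for which some $(0,z,\sigma_0)$ is diffractive and one of the following holds:
\begin{itemize}
\item[(a)] the medium is isotropic near $y$;
\item[(b)] $\sigma_0$ is the only multiple real root of $\det p(0,z,\cdot)$, it is double, $\dim\ker p(0,z,\sigma_0)=1$, and (1.4) has no non-zero solution of the form $e^{i\sigma_0\tau}e+\psi(\tau)$ with $e\in{\bf C}^d$, $\psi\in L^2$.
\end{itemize}
The last condition in (b) excludes the exceptional waves of the Barnett-Lothe theory \cite{BaL}.

A {\it ray} is a curve $(x(t),\xi(t))$, $t\in{\bf R}$, where $x(t)\in\overline\Omega$ is Lipschitz and $\xi(t)$ is defined only modulo $\nu$ when $x(t)\in\Gamma$, such that:
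\begin{itemize}
\item it is a free ray while $x(t)\in\Omega$;
\item $z(t)$ is locally Lipschitz while $x(t)$ is in the collar;
\item $z(t)\notin{\cal D}$ and $\dot z(t)\in{\cal W}(z(t))$ for almost every $t$ with $x(t)\in\Gamma$.
\end{itemize}
Thus a ray may change mode at each reflection. It is {\it absorbed} if there is a $t_0$ with $x(t_0)\in\Gamma_0$ near which it does not coincide with a free ray. For instance, a transversal reflection in $\Gamma_0$ is an absorption, while a diffractive contact is not. Our geometric assumption is that
$$\mbox{every ray that stays in a bounded set is absorbed.}\eqno{(1.5)}$$

In an isotropic medium these are the familiar rays. Let $c_P>c_S>c_R$ be the pressure, shear and Rayleigh speeds. Surface waves exist exactly when $c_R|\eta|=1$. Since $c_R^2|\eta|^2-1$ is the minimum of $\ell_\phi/(\rho\|\phi\|^2)$, their velocity is $H_{c_R|\eta|}$. Hence ${\cal W}(z)$ is empty unless $c|\eta|=1$ for one of the three speeds, and then ${\cal W}(z)=\{H_{c|\eta|}\}$. A ray is therefore either a Rayleigh geodesic on $\Gamma$ for all time, or it consists of pressure and shear rays which reflect, convert, and glide at non-diffractive points.

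The stationary problem associated with (1.2) is
$$(\Delta_e+\lambda^2\rho)u=f\quad\mbox{in }\Omega,\qquad(B-i\lambda A)u=0\quad\mbox{on }\Gamma.\eqno{(1.6)}$$
If $\Omega$ is unbounded, $u$ is required to be outgoing: its pressure and shear parts satisfy the Sommerfeld condition for the time dependence $e^{-i\lambda t}$. Set $\Omega_R=\Omega\cap\{|x|<R\}$. Our main result is the following.

\begin{Theorem} Assume (1.5). For every $R\gg1$ there are $C,\lambda_1>0$ such that the solutions of (1.6) with ${\rm supp}\,f\subset\overline{\Omega_R}$ satisfy
$$\|u\|_{L^2(\Omega_R)}\le C|\lambda|^{-1}\|f\|_{L^2(\Omega)},\qquad\lambda\in{\bf R},\ |\lambda|\ge\lambda_1.\eqno{(1.7)}$$
\end{Theorem}

For exterior domains, (1.7) is the estimate from which exponential decay of the local energy is derived in \cite[Theorem 1.3 and Corollary 1.4]{KV}. We do not discuss the exterior problem at low frequencies. For a bounded body, let
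$$E(t)=\int_\Omega\Big(\rho|\partial_tu|^2+\sum c_{ijkl}\partial_lu_k\partial_j\overline u_i\Big)dx.$$
An obvious necessary condition for its decay is that
$$(\Delta_e+\lambda^2\rho)u=0,\quad Bu=0,\quad u|_{\Gamma_0}=0,\quad\lambda\in{\bf R}\quad\Longrightarrow\quad u=0.\eqno{(1.8)}$$

\begin{corol} Let $\Omega$ be bounded and assume (1.5) and (1.8). Then there are $C,\alpha>0$ such that all finite energy solutions of (1.2) satisfy
$$E(t)\le Ce^{-\alpha t}E(0),\qquad t\ge0.\eqno{(1.9)}$$
Condition (1.8) is automatic if the medium is isotropic, or if it is real-analytic near $\overline\Omega$; in particular, it holds for every homogeneous crystal.
\end{corol}

By Russell's principle \cite{Ru}, (1.9) implies that every finite energy state can be brought to rest in a fixed time $T$ by a traction in $L^2((0,T)\times\Gamma_0)$.

We do not claim that (1.5) is always necessary. A ray that changes mode need not carry a solution by itself, and at degenerate points the convex hulls may contain velocities that no wave has. In the classical multiplier geometry, however, we get a complete answer.

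\begin{Theorem} Let $d=3$ and let the medium be homogeneous and isotropic. Suppose that $a$ vanishes to infinite order on $\Gamma\setminus\Gamma_0$ and that, for some $x_0\in{\bf R}^3$,
$$(x-x_0)\cdot\nu(x)\le0\quad\mbox{on }\Gamma\setminus\Gamma_0.\eqno{(1.10)}$$
Then (1.7) holds if and only if every complete geodesic of $\Gamma$ meets $\Gamma_0$. If $\Omega$ is bounded, this is also equivalent to (1.9).
\end{Theorem}

The assumption on $a$ is used only for the necessity, and it is automatic if $\Gamma\setminus\Gamma_0$ is the closure of its interior. Outside a star-shaped obstacle (1.10) holds for every $\Gamma_0$. So the geodesic condition of \cite{KV} is exactly the condition for the non-trapping estimate, and convexity is not needed. As a bounded example, a ball damped on a spherical cap is exponentially stable if and only if the cap is larger than a hemisphere.

We argue by contradiction with semi-classical measures, as in \cite{GL}, \cite{BL}, \cite{Bu}; for two-scale measures at a boundary see \cite{Mi}. Convex sets of velocities go back to the propagation cones of \cite{I}. Transport of measures along non-unique rays appears, for rough scalar equations, in \cite{BDL}. Two steps are specific to our problem. First, we split off the energy lying within $O(|\lambda|^{-1})$ of $\Gamma$ and show that it consists of surface waves. Together with the rest it satisfies a single conservation law, so no parametrix is needed. Secondly, we exclude creeping by a multiplier on the Airy scale $|\lambda|^{-2/3}$, the scale of the trace estimates in \cite{Tat}.

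\section{Proof of Theorem 1.1}

By complex conjugation we may take $\lambda>0$. Set $h=\lambda^{-1}$, $P=-h^2\Delta_e-\rho$ and ${\cal B}=ihB$. The principal symbols of $P$ and ${\cal B}$ are $p$ and $b$. Sobolev spaces carry their semi-classical norms, and $\|\cdot\|_*$ is the norm of the antidual of $H^1(\Omega)$. We use the standard calculus (see \cite{Z}). Let
$$\fq_0(v,w)=\int_\Omega\Big(h^2\sum c_{ijkl}\partial_lv_k\partial_j\overline w_i-\rho v\cdot\overline w\Big)dx,\qquad\fq(v,w)=\fq_0(v,w)-ih\langle Av,w\rangle_\Gamma.$$
The boundary condition in (1.6) reads ${\cal B}v=-Av$, and Green's formula is
$$\langle Pv,w\rangle=\fq_0(v,w)+ih\langle{\cal B}v,w\rangle_\Gamma.\eqno{(2.1)}$$
For bounded $\Omega$ and small $h$, Korn's inequality gives
$${\rm Re}\,\fq(v,v)+2\langle\rho v,v\rangle\ge c\|v\|_{H^1}^2,\qquad c>0.\eqno{(2.2)}$$
We will derive Theorem 1.1 from the following propagation theorem, in which (1.5) is not assumed.

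\begin{Theorem} Let $\Omega$ be bounded and let $v=v_h\in H^1(\Omega)$, $h\to0$, be a sequence such that $\langle\rho v,v\rangle\to1$ and $\|\fq(v,\cdot)\|_*=o(h)$. After passing to a subsequence, there is a probability measure on the set of non-absorbed rays such that, for every $t$, the law of $x(t)$ is the weak limit of $\rho|v|^2dx$.
\end{Theorem}

If $\Omega$ is bounded, (1.5) says that no such sequence exists. In view of (2.2), this means that for small $h$
$$\|v\|_{H^1}\le Ch^{-1}\|\fq(v,\cdot)\|_*,\qquad v\in H^1(\Omega),\eqno{(2.3)}$$
which implies (1.7).

Let $\Omega$ be unbounded. Take $R$ so large that $\Gamma\subset\{|x|<R\}$ and the medium is homogeneous and isotropic for $|x|\ge R$. If (1.7) fails, there are outgoing solutions $v$ with $\|v\|_{L^2(\Omega_{R+3})}=1$ such that $Pv=o(h)$ is supported in $|x|\le R$. For $|x|>R$ the pressure and shear parts of $v$ are outgoing solutions of scalar Helmholtz equations. By ellipticity they are bounded in $H^1$ on the shell $R+1\le|x|\le R+2$. Beyond the shell, each is therefore the free outgoing resolvent of an $O(h)$ source supported in the shell. Hence $v$ is locally bounded in $H^1$, and over $|x|>R+2$ its matrix-valued semi-classical measure $M$ is carried by $\{x\cdot\xi>0\}$ (see \cite{Bu}).

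Let $\psi\in C_0^\infty$ be radial, non-increasing and equal to $1$ for $|x|\le R+2$. By (2.1),
$$\int\tr(\{p,\psi\}\,dM)=\lim 2h^{-1}{\rm Im}\,\fq_0(v,\psi v)=2\lim\langle Av,v\rangle_\Gamma\ge0.$$
The integrand is negative where $\psi'<0$. So $v\to0$ in $H^1_{loc}(\{|x|>R+2\})$. Cutting $v$ off in $R+3<|x|<R+4$ and normalizing, we obtain a sequence to which Theorem 2.1 applies in $\Omega_{R+5}$, with $A=0$ on the outer sphere. Almost all the resulting rays stay in $|x|\le R+2$. This contradicts (1.5).

\vskip 10pt
{\it Proof of Theorem 2.1.} We pass to subsequences without comment. By (2.2), $v$ is bounded in $H^1$, and we first improve its regularity. Since the traction problem is elliptic, a solution of $\fq(w,\cdot)=\langle g,\cdot\rangle$ satisfies
$$\|w\|_{H^{k+2}}\le C_k(\|g\|_{H^k}+\|w\|_{H^{k+1}}).$$
Put $F_0=\fq(v,\cdot)$. Using (2.2) and the Lax-Milgram lemma, solve successively
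$$\fq(w_j,\cdot)+2\langle\rho w_j,\cdot\rangle=F_j,\qquad F_{j+1}=2\langle\rho w_j,\cdot\rangle.$$
Then $\|w_j\|_{H^{2j+1}}\le C_j\|F_0\|_*$ and $\fq(v-w_0-\dots-w_j,\cdot)=F_{j+1}$. Letting $j\to\infty$ slowly as $h\to0$, we change $v$ by $o(h)$ in $H^1$ and obtain
$$\|v\|_{H^k}=O(1),\quad\|Pv\|_{H^k}=o(h)\quad\mbox{for all }k,\qquad{\cal B}v=-Av.\eqno{(2.4)}$$
Set $D=-ih\partial_s$. The imaginary part of $\fq(v,v)$ and the trace theorem give
$$\|a^{1/2}v\|_{L^2(\Gamma)}=o(1),\qquad\sup_s\|D^jv(s,\cdot)\|_{H^k(\Gamma)}=O(h^{-1/2}).\eqno{(2.5)}$$

For a matrix-valued $e\in C_0^\infty([0,s_0)\times T^*\Gamma)$, let $\Op(e)$ be its quantization on $\Gamma$, with $s$ as a parameter. For polynomials in $\sigma$, put $\Op(\sum e_j\sigma^j)=\sum\Op(e_j)D^j$. By (2.4), an identity between principal symbols gives an identity between these operators applied to $v$. The error is $O(h)$ in every $H^k$, and hence $O(h^{1/2})$ in $L^2(\Gamma)$. We will use this rule repeatedly.

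The function $a^{1/2}$ is Lipschitz, so $[a^{1/2},\Op(e)]=O(h)$ on $L^2(\Gamma)$ by Schur's test. Thus (2.5) gives $\|a^{1/2}\Op(e)v\|_{L^2(\Gamma)}=o(1)$, and by (1.3)
$$\|{\cal B}v\|_{L^2(\Gamma)}=o(1),\qquad\langle{\cal B}v,\Op(e)v\rangle_\Gamma=o(1)\eqno{(2.6)}$$
for every $e$ independent of $\sigma$. We now separate the bulk energy from the surface energy.

\begin{lemma} There exist a non-negative matrix-valued measure $M$ on $\Sigma$, a finite measure $\mu_\Gamma$ on $T^*\Gamma$ vanishing over $\Gamma_0$, and measurable families $\phi_\alpha(z,\cdot)$, $1\le\alpha\le d$, each a surface wave or zero for almost every $z$, with the following properties.

(i) $pM=0$, and over $\Omega$ the measure $M$ is the semi-classical measure of $v$.

(ii) $\tr(\partial_\sigma p\,M)=0$ on $\{s=0\}$.

(iii) For all $e(s,z)$ and $j,k\ge0$,
$$\langle\Op(e)D^jv,D^kv\rangle\to\int\sigma^{j+k}\tr(e\,dM)+\int\sum_\alpha\langle e(0,z)D_\tau^j\phi_\alpha,D_\tau^k\phi_\alpha\rangle_{L^2({\bf R}^+)}\,d\mu_\Gamma.\eqno{(2.7)}$$
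\end{lemma}

{\it Proof.} The vector $W=(v,Dv)$ satisfies
$$DW=\Op(N)W+O(h),\qquad N=\begin{pmatrix}0&I\\-p_2^{-1}p_0&-p_2^{-1}(p_1+p_1^*)\end{pmatrix},\eqno{(2.8)}$$
where $\Op(N)$ is a tangential differential operator. Put $U(\tau)=h^{1/2}W(h\tau,\cdot)$ and $N_0=N|_{s=0}$. For bounded $\tau$, the function $U(\tau)$ is bounded in every $H^k(\Gamma)$ and $D_\tau U=\Op(N_0)U+O(h)$. For $\chi\in C_0^\infty(T^*\Gamma)$, differentiating $\Op(\chi e^{i(\tau-\tau')N_0})U(\tau')$ in $\tau'$ gives
$$\Op(\chi)U(\tau)=\Op(\chi e^{i\tau N_0})U(0)+O(h).$$
Let $G(z,\tau)$ be the matrix solution of (1.4) with $G(z,0)=I$. Using (2.6) to express $Dv|_\Gamma$, and (2.8) for the higher derivatives, we get
$$h^{1/2}\Op(\chi)(D^jv)(h\tau,\cdot)=\Op\big(\chi D_\tau^jG(\cdot,\tau)\big)h^{1/2}v|_\Gamma+o(1)$$
in $L^2(\Gamma)$, locally uniformly in $\tau$.

Write the semi-classical measure of the bounded sequence $h^{1/2}v|_\Gamma$ as $\sum_\alpha e_\alpha e_\alpha^*\,\mu_\Gamma$, where $\mu_\Gamma$ is its trace and the vectors $e_\alpha(z)$ are measurable. By (2.5), $\mu_\Gamma$ vanishes over $\Gamma_0$. Set $\phi_\alpha=Ge_\alpha$. The part of the left side of (2.7) coming from $s\le Lh$ then converges to the last term of (2.7), with ${\bf R}^+$ replaced by $(0,L)$. Take $j=k$ and let $e$ increase to $I$ and $L$ to $\infty$. By (2.4),
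$$\int\sum_\alpha\|D_\tau^j\phi_\alpha\|^2_{L^2({\bf R}^+)}\,d\mu_\Gamma<\infty.$$
So almost every $\phi_\alpha$ is a surface wave or zero.

We may assume that $\lim_h\|v\|_{H^k(s\le Lh)}$ exists for all integers $k,L$. It is increasing and bounded in $L$. Hence we can choose $L_h\to\infty$ so slowly that $hL_h\to0$ and
$$\lim_{L\to\infty}\limsup_{h\to0}\|v\|_{H^k(Lh\le s\le2L_hh)}=0\quad\mbox{for every }k.\eqno{(2.9)}$$
Let $\beta$ be smooth, with $\beta=0$ on $(-\infty,1]$ and $\beta=1$ on $[2,\infty)$. Set $v^b=\beta(s/(L_hh))v$, extended by zero outside $\Omega$, and extend the coefficients smoothly. Then $v^b$ is bounded in every $H^k({\bf R}^d)$. By (2.9), the commutator of $P$ with the cut-off contributes $o(L_h^{-1})$ to $Pv^b$, with support in $s\le2L_hh$. Therefore
$$\|Pv^b\|=o(1),\qquad\|sPv^b\|_{L^2(s<s_0)}=o(h).\eqno{(2.10)}$$
Let $M$ be the semi-classical measure of $v^b$. Then (i) follows from (2.10). We obtain (iii) by splitting the integral at $s=Lh$ and $s=2L_hh$ and using (2.9).

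Finally, let $Q$ be the quantization on ${\bf R}^d$ of a scalar $q\in C_0^\infty(T^*{\bf R}^d)$ supported near $\Gamma$. Since $[s,Q]=O(h)$, (2.10) gives $\langle[P,sQ]v^b,v^b\rangle=o(h)$. Hence $\int\tr(\{p,sq\}\,dM)=0$. Replace $q$ by $q\chi(s/\epsilon)$, where $\chi\in C_0^\infty({\bf R})$ and $\chi(0)=1$. As $\epsilon\to0$, the brackets converge boundedly to $1_{\{s=0\}}q\,\partial_\sigma p$, which proves (ii).
\eproof

Define two measures and two vector fields by
$$\mu_b=\rho\,\tr M,\qquad V_b\,\mu_b=\tfrac12\tr(H_pM),$$
$$\mu_s=\sum_\alpha\rho\|\phi_\alpha\|^2\mu_\Gamma,\qquad V_s\,\mu_s=\tfrac12\sum_\alpha H_{\ell_{\phi_\alpha}}\,\mu_\Gamma.$$
We identify $T^*\Gamma$ with $\{s=\sigma=0\}$. By Lemma 2.2, the projection of $\mu_b+\mu_s$ to $\overline\Omega$ is the weak limit of $\rho|v|^2dx$. Moreover, $V_b\in{\cal V}$ and $V_s\in{\cal W}$ almost everywhere, and
$$V_bs=0\quad\mbox{for $\mu_b$-almost every point of }\{s=0\}.\eqno{(2.11)}$$
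A surface wave at $z$ satisfies $\ell_\phi(z)=0$. Korn's inequality in a half-space then gives $|\eta|^2\|\phi\|^2+\|D_\tau\phi\|^2\le C\|\phi\|^2$. So both measures have compact support and both vector fields are bounded.

\begin{lemma} Let $q(x,\xi)$ be smooth and independent of $\sigma$ for $x$ in a neighbourhood of $\Gamma\setminus\Gamma_0$. Then
$$\int V_bq\,d\mu_b+\int V_sq\,d\mu_s=0.\eqno{(2.12)}$$
\end{lemma}

{\it Proof.} We may suppose $q$ real. If $q$ is supported over $\Omega$, this is the usual commutator identity. By a partition of unity, two cases remain.

First let $q=q(s,z)$ have compact support, and let $Q=\Op(q)$ be symmetrized in $L^2(\Omega)$. By (2.1), (2.4) and (2.6), ${\rm Im}\,\fq_0(v,Qv)=o(h)$. In the collar,
$$\fq_0(v,w)=\langle P_2Dv,Dw\rangle+\langle P_1v,Dw\rangle+\langle Dv,P_1w\rangle+\langle P_0v,w\rangle,$$
where the $P_j$ are tangential operators with principal symbols $p_j$, and $P_0,P_2$ are symmetric. Commuting the scalar operator $Q$ with $P_j$ and $D$ requires no integration by parts in $s$, and gives
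$$2h^{-1}{\rm Im}\,\fq_0(v,Qv)=\langle\Op(\{p_2,q\})Dv,Dv\rangle+2{\rm Re}\,\langle\Op(\{p_1,q\})v,Dv\rangle$$
$$+\langle\Op(\{p_0,q\})v,v\rangle+2{\rm Re}\,\langle\Op(b\,\partial_sq)v,v\rangle+O(h).$$
Apply (2.7). As $b+b^*=\partial_\sigma p$, the bulk terms add up to $2\int V_bq\,d\mu_b$. The surface parts of the first three terms add up to $2\int V_sq\,d\mu_s$. The surface part of the fourth vanishes, because for a solution of (1.4) the flux ${\rm Re}\,\langle b(0,z,D_\tau)\phi,\phi\rangle$ is independent of $\tau$ and is zero at $\tau=0$.

Next let $q$ be supported in the collar over a compact subset of $\Gamma_0$. By $C^1$ approximation on the compact set $\Sigma$, we may take $q=e(s,z)\sigma^k$. Put $Q=\Op(q)$. For every $\chi\in C_0^\infty(T^*\Gamma_0)$ and every $j$,
$$\Op(\chi)D^jv|_\Gamma=o(1)\quad\mbox{in }L^2(\Gamma).$$
This follows from (2.5) for $j=0$, from (2.6) for $j=1$, and from (2.8) by induction for $j\ge2$. Hence (2.1) and (2.4) give
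$$\langle[P,Q]v,v\rangle=ih\langle{\cal B}Qv,v\rangle_\Gamma+ih\langle Qv,{\cal B}v\rangle_\Gamma+o(h)=o(h).$$
Since $\mu_\Gamma$ vanishes over $\Gamma_0$, (2.7) yields $\int\tr(\{p,q\}\,dM)=0$.
\eproof

The next proposition is proved in Section 3.

\begin{prop} The measure $\mu_b+\mu_s$ gives no mass to $\{s=0,\ z\in{\cal D}\}$.
\end{prop}

We can now construct the rays. Choose $m\in C^\infty(\overline\Omega)$, positive in $\Omega$, with $m=s^2+a(y)$ near $\Gamma$ and $m=1$ outside $\{s<s_0/2\}$. Define
$$\Phi(x,\xi)=(x,\xi-(1-m)\sigma n)\in{\bf R}^{2d}.$$
In the collar this is the map $(s,z,\sigma)\mapsto(s,z,m\sigma)$. It is a diffeomorphism where $m>0$, and it forgets $\sigma$ exactly over $\Gamma\setminus\Gamma_0$.

For smooth $F$ and small $\epsilon$, Lemma 2.3 applies to the function obtained from $F\circ\Phi$ by replacing $m$ with $m\beta(m/\epsilon)$. Since $dm=0$ where $m=0$, the differentials of these functions converge to $d(F\circ\Phi)$ pointwise and locally boundedly. Thus (2.12) holds for $q=F\circ\Phi$. Put
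$$\mu=\Phi_*(\mu_b+\mu_s),\qquad X\mu=\Phi_*\big(d\Phi(V_b)\mu_b+d\Phi(V_s)\mu_s\big).$$
Then $\mu$ is a probability measure, $X$ is a bounded Borel vector field, and ${\rm div}(X\mu)=0$.

Where $m>0$, we have $X=d\Phi(V_b)$. Where $m=0$, $X$ is an average of $d\Phi(V_b)$ and $d\Phi(V_s)$ over a fibre of $\Phi$. So, by (2.11) and Proposition 2.4, at $\mu$-almost every point over $\Gamma$ we have $z\notin{\cal D}$ and the $z$-component of $X$ lies in ${\cal W}(z)$.

We use the superposition principle \cite[Theorem 8.2.1]{AGS}: if $\mu$ is a compactly supported probability measure, $X$ is bounded and ${\rm div}(X\mu)=0$, then there is a probability measure on the integral curves $\gamma:[0,1]\to{\bf R}^{2d}$ of $X$ under which each $\gamma(t)$ has law $\mu$. Conditioning on the endpoints and gluing at integer times, we obtain the same statement on ${\bf R}$. By Fubini's theorem, almost every curve avoids a given $\mu$-null set for almost every $t$. Such a curve is Lipschitz and satisfies the conditions required of a ray on $\Gamma$. Wherever $m>0$, in particular near each of its points over $\Gamma_0$, it is the image of a free ray. It is therefore a non-absorbed ray.
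\eproof

{\it Remark.} Apart from Proposition 2.4, this proof uses only uniform bounds on the coefficients and the limits of the principal symbols. It therefore allows coefficients that depend on $h$ and converge in $C^\infty$. Consequently, if $\Omega$ is bounded and ${\cal D}=\emptyset$, then (1.5) for one medium gives (2.3) for all nearby media. For example, a cap larger than a hemisphere also stabilizes every homogeneous ball of sufficiently weak anisotropy.

\section{Proof of Proposition 2.4}

We regard functions on the collar as functions of $s$ with values in $L^2(\Gamma)$. The following lemma uses no boundary condition.

\begin{lemma} Let ${\cal S}(s)$ and ${\cal R}(s)$ be smooth families of bounded self-adjoint operators. Set $\widetilde D=D-{\cal S}$ and $\dot{\cal R}=\partial_s{\cal R}+ih^{-1}[{\cal R},{\cal S}]$. Let $u$ be smooth and supported in $[0,s_0)$, and put $F=(\widetilde D^2-{\cal R})u$. Then
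$$\big|\,\|\widetilde Du(0)\|^2+\langle{\cal R}u(0),u(0)\rangle\big|\le|\langle\dot{\cal R}u,u\rangle|+2h^{-1}\|F\|\,\|\widetilde Du\|.\eqno{(3.1)}$$
If moreover $\langle\dot{\cal R}u(s),u(s)\rangle\ge c_0\|u(s)\|^2-\delta$ for all $s$, with $c_0>0$ and $\delta\ge0$, then
$$\|u\|^2\le Ch^{-1}\|F\|\big(\|\widetilde Du\|+h^{1/3}\|u\|\big)+Ch^{1/3}|\langle\widetilde Du(0),u(0)\rangle|+C\delta,\eqno{(3.2)}$$
where $C$ depends only on $c_0$ and $s_0$.
\end{lemma}

{\it Proof.} Conjugating by the unitary solution of $DU={\cal S}U$, $U(0)=I$, we reduce to ${\cal S}=0$. Then $F=-h^2u''-{\cal R}u$, and (3.1) follows by integrating
$$\frac d{ds}\big(\|hu'\|^2+\langle{\cal R}u,u\rangle\big)=\langle{\cal R}'u,u\rangle-2{\rm Re}\,\langle F,u'\rangle.$$
Now let $\chi(s)=\tanh(s/l)$ with $l^3=4h^2/c_0$. Since $\chi(0)=\chi''(0)=0$, integration by parts gives
$${\rm Re}\int\langle F,\chi u'+\tfrac12\chi'u\rangle\,ds=\int\Big(h^2\chi'\|u'\|^2-\frac{h^2}4\chi'''\|u\|^2+\frac\chi2\langle{\cal R}'u,u\rangle\Big)ds+\frac{h^2}{2l}{\rm Re}\,\langle u'(0),u(0)\rangle.$$
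We have $\chi'>0$, $0\le\chi<1$ and
$$-\frac{h^2}4\chi'''+\frac{c_0}2\chi=\frac{c_0}8\big((1-\chi^2)(1-3\chi^2)+4\chi\big)\ge\frac{c_0}8.$$
As $h/l=O(h^{1/3})$, this proves (3.2).
\eproof

Fix $z_0\in{\cal D}$. Below, a {\it cut-off} is a real scalar symbol $q(s,z)$ supported in a sufficiently small neighbourhood of $(0,z_0)$. Symbols defined only near this point are extended with compact support. Suppose that $\sigma_*(s,z)$ and $r(s,z)$ are real, and that matrices $\Lambda,\Lambda'$, polynomial in $\sigma$, satisfy
$$g\Lambda=\Lambda'p,\qquad g:=(\sigma-\sigma_*)^2-r,\eqno{(3.3)}$$
near $(0,z_0)$. Let ${\cal S},{\cal R}$ be self-adjoint quantizations of $\sigma_*,r$. Then $\dot{\cal R}$ has principal symbol $\{\sigma-\sigma_*,r\}$, and $u=\Op(q\Lambda)v$ satisfies $(\widetilde D^2-{\cal R})u=O(h)$. By (3.1),
$$\|\widetilde Du(0)\|^2+\langle{\cal R}u(0),u(0)\rangle=O(1).\eqno{(3.4)}$$
Note also that, by (2.5), the $O(h)$ errors of the calculus contribute only $O(1)$ to quadratic expressions on $\Gamma$.

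\begin{lemma} One can choose $\sigma_*,r,\Lambda$ satisfying (3.3) so that, near $(0,z_0)$:

(i) $\{\sigma-\sigma_*,r\}>0$;

(ii) $\mu_s=0$, and on $\{s=0\}$ the measure $\mu_b$ is carried by $\{r=0,\ \sigma=\sigma_*\}$, where $\Lambda$ is injective on $\ker p$;

(iii) for every cut-off $q$, the function $u=\Op(q\Lambda)v$ satisfies $\langle\widetilde Du(0),u(0)\rangle=O(1)$.
\end{lemma}

{\it Proof.} We begin with case (b) in the definition of ${\cal D}$. The eigenvalues of the matrix $N$ in (2.8) are the roots of the real polynomial $\det p$. The two roots near $\sigma_0$ are the zeros of a factor $g=(\sigma-\sigma_*)^2-r$ with smooth real coefficients, and $r(0,z_0)=0$. Near $(0,z_0,\sigma_0)$, $g$ is a non-vanishing multiple of a simple eigenvalue of $p$. At that point $H_g^2s=2\{\sigma-\sigma_*,r\}$, so (i) is the diffractive condition.

Let $\Pi_0$ be the spectral projection of $N$ for these two roots. Let $\Pi_j$ be the projections for the other real roots $\sigma_j$, and $\Pi_\pm$ those for the remaining roots with $\pm{\rm Im}\,\sigma>0$. All of them are smooth near $(0,z_0)$. Put $\Lambda=\Pi_0\binom I{\sigma I}$. Then (3.3) follows from
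$$g\Pi_0=\Pi_0(\sigma+N-2\sigma_*)(\sigma-N),\qquad(\sigma-N)\binom I{\sigma I}=\binom0{p_2^{-1}p}.$$
At $\sigma=\sigma_*$, $r=0$, we have $\Lambda e=(e,\sigma e)$ for $e\in\ker p$. At a simple root the normal velocity is not zero. So (2.11) gives the assertions in (ii) about $\mu_b$ and $\Lambda$.

It remains to prove that $Y=\Op(q)W|_\Gamma$ is bounded in $L^2(\Gamma)$; this gives both $\mu_s=0$ and (iii). By (2.8), $W_j=\Op(q\Pi_j)W$ satisfies $(D-\Op(\sigma_j))W_j=O(h)$. Integrating $\frac d{ds}\|W_j\|^2$, we get $W_j(0)=O(1)$.

Similarly, $W_-=\Op(q\Pi_-)W$ satisfies $(D-\Op(N_-))W_-=O(h)$, where $N_-=N\Pi_--i(I-\Pi_-)$ has its spectrum in the lower half-plane. Choose an inner product on ${\bf C}^{2d}$ for which ${\rm Im}\,N_-<0$ near $(0,z_0)$. By G{\aa}rding's inequality, $\frac d{ds}\|W_-\|^2$ is bounded below by a function that is $O(1)$ in $L^1$. Hence $W_-(0)=O(1)$.

Finally, if $|r|\le\epsilon_0^2$ near ${\rm supp}\,q$, then (3.4) and (2.8) give
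$$\|\Op((N-\sigma_*)\Pi_0)Y\|\le\|\widetilde Du(0)\|+O(1)\le C\epsilon_0\|Y\|+O(1).$$
Consider at $(0,z_0)$ the linear map
$$w=(w_1,w_2)\mapsto\big(p_2w_2+p_1w_1,\ (\Pi_jw)_j,\ \Pi_-w,\ (N-\sigma_0)\Pi_0w\big).$$
An element of its kernel is the Cauchy datum of a solution of (1.4) of the form $e^{i\sigma_0\tau}e+\psi$ with $\psi\in L^2$. By (b), the map is injective. Ellipticity, (2.6) and the preceding bounds give $\|Y\|\le C\epsilon_0\|Y\|+O(1)$. Thus $Y=O(1)$ if the neighbourhood is small enough.

In case (a) we have
$$\rho^{-1}p=(c_S^2|\xi|^2-1)I+(c_P^2-c_S^2)\xi\xi^T,\qquad be=\lambda_0(\xi\cdot e)n+\mu_0\big(\sigma e+(n\cdot e)\xi\big).$$
Set
$$\Lambda_P=\xi^T,\qquad\Lambda_V=\sigma\zeta^T-|\zeta|^2n^T,$$
and let $\Lambda_H$ be the orthogonal projection onto $\{\zeta,n\}^\perp$. Then (3.3) holds with $\sigma_*=0$ for $\Lambda_P$ and $r_P=c_P^{-2}-|\zeta|^2$. Since $\Lambda_V\xi=\Lambda_H\xi=0$, it also holds for $\Lambda_V,\Lambda_H$ and $r_S=c_S^{-2}-|\zeta|^2$. If $r_P(0,z_0)=0$, take $\Lambda=\Lambda_P$, $r=r_P$. If $r_S(0,z_0)=0$, take $\Lambda=\binom{\Lambda_V}{\Lambda_H}$, $r=r_S$. Then (i) is the diffractive condition, and (ii) follows from (2.11) and $c_R<c_S<c_P$.

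Put $\varkappa=1-2c_S^2|\zeta|^2$. Modulo the rows of $p$ and $b$, with coefficients independent of $\sigma$,
$$c_P^2\Lambda_P\equiv2c_S^2\zeta^T,\quad\Lambda_V\equiv-2|\zeta|^2n^T,\quad\sigma\Lambda_H\equiv0,\quad c_P^2\sigma\Lambda_P\equiv\varkappa n^T,\quad c_S^2\sigma\Lambda_V\equiv\varkappa\zeta^T.$$
The first three relations are the components of $b$ along $n$, $\zeta$ and $\{\zeta,n\}^\perp$. The last two then follow from
$$\rho^{-1}n^Tp=c_P^2\sigma\Lambda_P-c_S^2\Lambda_V-n^T,\qquad\rho^{-1}\zeta^Tp=c_P^2|\zeta|^2\Lambda_P+c_S^2\sigma\Lambda_V-\zeta^T.$$
Let $u_P,u_V,u_H$ be the corresponding functions $\Op(q\Lambda_\bullet)v$. Set $f_1=\Op(q\zeta^T)v|_\Gamma$, $f_2=\Op(qn^T)v|_\Gamma$ and $K=\Op(\varkappa)$. On $\Gamma$ we obtain
$$\begin{array}{lll}
u_P=J_1f_1+{\cal E},&Du_P=J_2Kf_2+{\cal E},&\\
u_V=J_3f_2+{\cal E},&Du_V=J_4Kf_1+{\cal E},&Du_H={\cal E}.
\end{array}\eqno{(3.5)}$$
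Here the $J_i$ are scalar and elliptic near $z_0$, and ${\cal E}$ stands for terms of the form $\Op(e){\cal B}v+O(h^{1/2})$. By (2.5) and (2.6), ${\cal E}=o(1)$ and $\langle{\cal E},\Op(e')v\rangle_\Gamma=O(1)$ for every $e'(z)$.

If $r_P(0,z_0)=0$, then $r_S>0$ near $(0,z_0)$. So (3.4) for $u_V$ shows that $f_2$ and $Kf_1$ are bounded. Moving $K$ to the other factor, we get $\langle Du_P,u_P\rangle_\Gamma=O(1)$. This includes the case $\lambda_0=0$, in which $\varkappa(0,z_0)=0$.

If $r_S(0,z_0)=0$, then $\varkappa(0,z_0)=-1$. Applying (3.4) to $u_P$ and to $u_V$, we find
$$\|f_2\|\le C\|f_1\|+O(1),\qquad\|f_1\|\le C\epsilon_0\|f_2\|+O(1),$$
where $|r_S|\le\epsilon_0^2$ near ${\rm supp}\,q$. Hence $f_1,f_2=O(1)$ and $\langle Du_V,u_V\rangle_\Gamma=O(1)$. Finally, $\langle Du_H,u_H\rangle_\Gamma=O(1)$ by the last relation in (3.5). This proves (iii).
\eproof

Fix a cut-off $q$ equal to $1$ near $(0,z_0)$, and put $u=\Op(q\Lambda)v$, $F=(\widetilde D^2-{\cal R})u$. By (2.7) and Lemma 3.2(ii), the limits of quadratic expressions in $u$ are given by the measure $\mu_u=q^2\tr(\Lambda M\Lambda^*)$, up to the Jacobian of the collar. By (3.3), this measure is carried by $\{(\sigma-\sigma_*)^2=r\}$.

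Choose $\chi\in C_0^\infty((-1,1))$ with $0\le\chi\le1$ and $\chi(0)=1$, and set
$$\chi_\epsilon=\chi(s/\epsilon)\chi(r/\epsilon),\qquad u_\epsilon=\Op(\chi_\epsilon)u.$$
Since $\{r,\chi_\epsilon\}=0$, for fixed $\epsilon$ we have
$$F_\epsilon:=(\widetilde D^2-{\cal R})u_\epsilon=\Op(\chi_\epsilon)F-2ih\,\Op(\{\sigma-\sigma_*,\chi_\epsilon\})\widetilde Du+O(h^2).$$
The bracket here is $O(\epsilon^{-1})$, and on its support $|\sigma-\sigma_*|\le\epsilon^{1/2}$ $\mu_u$-almost everywhere. Therefore, with $C$ independent of $\epsilon$,
$$\limsup_{h\to0}h^{-1}\|F_\epsilon\|\le C\epsilon^{-1/2},\qquad\limsup_{h\to0}\|\widetilde Du_\epsilon\|^2\le C\epsilon\,\mu_u(0<r\le\epsilon).$$
By Lemma 3.2(i) and G{\aa}rding's inequality, (3.2) applies to $u_\epsilon$, with $c_0$ independent of $\epsilon$ and $\delta=O(h^\infty)$. By Lemma 3.2(iii) for the cut-off $q\chi_\epsilon$, its boundary term is $O(h^{1/3})$. Letting $h\to0$, we obtain
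$$\mu_u(s=r=0)\le C\mu_u(0<r\le\epsilon)^{1/2}.$$
The right side tends to zero with $\epsilon$. By Lemma 3.2(ii), $\mu_b+\mu_s$ has no mass on $\{s=0\}$ near $z_0$.
\eproof

\section{Proof of Corollary 1.2}

Let ${\cal H}$ be the space of pairs $(u,v)\in H^1\times L^2$, with $u$ taken modulo infinitesimal rigid motions, equipped with the energy norm. Problem (1.2) defines a contraction semi-group on ${\cal H}$. Its generator is ${\cal G}(u,v)=(v,\rho^{-1}\Delta_eu)$, with the boundary condition $Bu+Av=0$, and has compact resolvent. By the Gearhart-Pr\"uss theorem \cite{Pr}, (1.9) holds if and only if the resolvent exists and is uniformly bounded on the imaginary axis.

Suppose that $({\cal G}+i\lambda)(u,v)=f=(f_1,f_2)$ with $\lambda=h^{-1}\gg1$. Eliminating $u$ by means of $v+i\lambda u=f_1$, we find
$$\fq(v,w)=h^2\int_\Omega\sum c_{ijkl}\partial_l(f_1)_k\partial_j\overline w_i\,dx+ih\langle\rho f_2,w\rangle.$$
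Thus $\|\fq(v,\cdot)\|_*\le Ch\|f\|_{\cal H}$. By (2.3), $\|v\|_{H^1}\le C\|f\|_{\cal H}$, and so $\|(u,v)\|_{\cal H}\le C\|f\|_{\cal H}$. Negative $\lambda$ are treated by conjugation.

If $({\cal G}+i\lambda)(u,v)=0$ with $\lambda$ real, the energy identity gives $Av=0$ on $\Gamma$. Then $v$ satisfies the hypotheses of (1.8); when $\lambda=0$, it is a rigid motion. So $v=0$, and consequently $u=0$ in the quotient. This proves (1.9).

A function as in (1.8) has zero Cauchy data on $\Gamma_0$. Its extension by zero across $\Gamma_0$ therefore solves the system and vanishes on an open set. With analytic coefficients the solution is analytic, hence zero. With smooth isotropic coefficients it is zero by the unique continuation theorem for the Lam\'e system \cite{AITY}.
\eproof

\section{Proof of Theorem 1.3}

Suppose that every geodesic meets $\Gamma_0$. We verify (1.5). Rayleigh geodesics are absorbed, since no point of $\Sigma$ lies over $\{c_R|\eta|=1\}$. Consider any other ray, and suppose it is bounded and not absorbed. On the closed set $I=\{t:x(t)\in\Gamma\setminus\Gamma_0\}$ define
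$$\Theta(t)=(x(t)-x_0)\cdot\zeta(t).$$
This function is bounded and locally Lipschitz.

On a component $(t_1,t_2)$ of ${\bf R}\setminus I$ the ray is free, so $\xi$ is constant and $\xi\cdot\dot x=1$. In particular, the component is bounded. Since $s\ge0$, we have $\sigma(t_1+)\ge0\ge\sigma(t_2-)$. By (1.10),
$$\Theta(t_2)-\Theta(t_1)=t_2-t_1+\sigma(t_1+)\,(x(t_1)-x_0)\cdot n-\sigma(t_2-)\,(x(t_2)-x_0)\cdot n\ge t_2-t_1.$$
For almost every $t\in I$ the ray glides with speed $c=c_P$ or $c_S$ at a non-diffractive point. This means that $c|\zeta|=1$, $\dot x=c^2\zeta$ and $\dot\zeta=\kappa n$ with $\kappa\ge0$. Hence $\dot\Theta=1+\kappa(x-x_0)\cdot n\ge1$. Extending $\Theta$ linearly across the gaps of $I$, we obtain a bounded locally Lipschitz function on ${\bf R}$ with $\dot\Theta\ge1$, which is impossible. Thus (1.5) holds, and Theorem 1.1 and Corollary 1.2 apply.

For bounded $\Omega$, (1.9) implies (1.7): take $f_1=0$ in Section 4. It remains to show that (1.7) fails if a geodesic avoids $\Gamma_0$. We prove this for a class of anisotropic media as well.

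Let $d=3$. Suppose that each half-line from the origin in a fibre of $T^*\Gamma$ contains a point which carries a surface wave and over which $\Sigma$ has no point. These points form a hypersurface $\Sigma_R=\{p_R=1\}$, with $p_R$ homogeneous of degree one. Suppose also that their surface waves form a trivial line bundle. Both conditions hold for isotropic media, with $p_R=c_R|\eta|$.

Under these conditions Hansen \cite[Theorem 1]{Ha} proved the following; for the isotropic case see also \cite{St}. There exist:
\begin{itemize}
\item a scalar self-adjoint elliptic pseudo-differential operator ${\cal L}$ on $\Gamma$, of order one and independent of $h$, with principal symbol $p_R$;
\item semi-classical operators $J,\widetilde J$ of order zero, with $J^*J$ elliptic on $\Sigma_R$;
\item an operator ${\cal K}$, whose values are supported in the collar,
\end{itemize}
such that, modulo $O(h^\infty)$,
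$$P{\cal K}=0,\qquad B{\cal K}J=\widetilde J({\cal L}-h^{-1}),\qquad{\cal K}|_\Gamma=I\ \mbox{ microlocally near }\Sigma_R.\eqno{(5.1)}$$

\begin{prop} Assume these two conditions, and let $a$ vanish to infinite order on $\Gamma\setminus\Gamma_0$. If a complete integral curve $\gamma$ of $H_{p_R}$ in $\Sigma_R$ never passes over $\Gamma_0$, then (1.7) fails.
\end{prop}

{\it Proof.} Fix $T\gg1$ and $0\ne\chi\in C_0^\infty((-1,1))$. Let $g_k$ be a normalized Gaussian coherent state at $\gamma(0)$, with semi-classical parameter $k^{-1}$. Set
$$g(\lambda)=\int\chi(t/T)e^{it(\lambda-{\cal L})}g_k\,dt.$$
By Plancherel's formula,
$$\int\|g(\lambda)\|^2d\lambda=2\pi T\|\chi\|^2,\qquad\int\|({\cal L}-\lambda)g(\lambda)\|^2d\lambda=2\pi T^{-1}\|\chi'\|^2.$$
Since $\|({\cal L}-k)g_k\|=O(k^{1/2})$, the region $|\lambda-k|>k^{2/3}$ contributes $o(1)$ to the first integral as $k\to\infty$. Hence, for large $k$, there is a $\lambda$ with $|\lambda-k|\le k^{2/3}$ such that $g=g(\lambda)$ satisfies
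$$\|g\|\ge k^{-1},\qquad\|({\cal L}-\lambda)g\|\le CT^{-1}\|g\|,$$
with $C$ independent of $T$. By Egorov's theorem in the class $S_{1/3}$, $g$ is microlocalized, modulo $O(k^{-\infty})$, within distance $O(k^{-1/3})$ of $\gamma([-T,T])$. There $A=O(k^{-\infty})$. So, with $h=\lambda^{-1}$, we have $AJg=O(h^\infty)$.

Put $v={\cal K}Jg$. The trace theorem, (2.1) and (5.1) give
$$\|v\|_{H^1}\ge ch^{1/2}\|g\|,\qquad\|\fq(v,\cdot)\|_*\le Ch^{3/2}T^{-1}\|g\|.$$
Let $T\to\infty$ slowly as $k\to\infty$. By (2.2), after normalization we obtain a sequence supported in the collar which satisfies the hypotheses of Theorem 2.1 in $\Omega_R$. Regularize it as in (2.4). If $\Omega$ is unbounded, multiply it also by a cut-off equal to $1$ on the collar and supported in $|x|<R$; the error is $o(h)$, because the regularization changed $v$ by $o(h)$ in $H^1$. The resulting functions have norm bounded below, satisfy the boundary condition in (1.6) and $Pv=o(h)$, and are outgoing since they have compact support. This contradicts (1.7).
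\eproof

\end{document}
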